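# Optimal inapproximability of training a single ReLU

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manurangsi and Reichman proved that the least squared error of a single ReLU on $m$ samples in dimension $n$ is NP-hard to approximate within $(nm)^{1/(\log\log nm)^{O(1)}}$. We show that it is NP-hard to distinguish error at most $m^{\varepsilon}$ from error at least $m^{1-\varepsilon}$, even when $n\le m$ and all features and labels are Boolean. We also give an $(n+3)$-approximation algorithm, so the exponent is optimal in both $n$ and $m$. With polynomially bounded integer features, we show that it is NP-hard to noticeably beat a constant predictor, even when some ReLU has error at most $m^\varepsilon$. The reductions are deterministic and do not use the PCP theorem.

## 1. Introduction

Write $[z]_+=\max(z,0)$. A *ReLU* is a function $f(x)=[\langle w,x\rangle+b]_+$. A *data set* is a multiset of $m$ samples $(x_i,y_i)\in\mathbb Q^n\times\mathbb Q$. The *error* of $f$ is $\sum_i(f(x_i)-y_i)^2$, and $\mathrm{OPT}$ is the least error of a ReLU.

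### 1.1 Previous results

Manurangsi and Reichman [MR] and Dey, Wang and Xie [DWX] independently showed that computing $\mathrm{OPT}$ is NP-hard. To our knowledge, the best NP-hardness factor stated for this problem is
$$(nm)^{1/(\log\log nm)^{O(1)}},$$
from [MR] and its extension by Goel, Klivans, Manurangsi and Reichman [GKMR]. On the algorithmic side, [DWX] achieve ratio $m/k$ for every constant $k$, and they point out the gap between the two bounds. Under an average-case assumption, constant factors are hard even for improper learners [DKMR].

For the related problem of minimizing the mistakes of a halfspace, the classical hardness factors are also subpolynomial [ABSS, AK]. It is moreover NP-hard to distinguish mistake rate $\varepsilon$ from $1/2-\varepsilon$ [GR, FGKP].

Very recently, Hair and Sahai [HS] announced $n^{1-\varepsilon}$-hardness for the minimum distance of linear codes over every field. If this includes $\mathbb Q$, standard arguments would transfer such a ratio to ReLU training with exponentially large features. The large numbers arise because a gap in Hamming weight gives no polynomial lower bound on the nonzero entries. That black-box transfer therefore does not apply to Boolean or polynomially bounded data, which is the setting of all our hardness results. We do not use [HS].

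### 1.2 New results

**Theorem 1 (Boolean data).** Fix $0<\varepsilon<1/2$. Given $m$ samples in $\{0,1\}^n\times\{0,1\}$ with $n\le m$, it is NP-hard to distinguish the following cases.

- **YES.** Some ReLU with $b=0$ takes only the values $0,1$ on the data and has error at most $m^\varepsilon$.
- **NO.** Every halfspace misclassifies at least $4m^{1-\varepsilon}$ samples. Consequently, every function $\sigma(\langle w,x\rangle+b)$ with $\sigma$ monotone has error at least $m^{1-\varepsilon}$.

Thus, for every $\varepsilon>0$, $\mathrm{OPT}$ is NP-hard to approximate within
$$\max(n,m)^{1-\varepsilon},\qquad\text{and hence within }(nm)^{1/2-\varepsilon},$$
with or without a bias. The same holds for minimizing the mistakes of a halfspace on the Boolean cube.

With labels in $\{0,1\}$, the constant function $1/2$ has error $m/4$. The next theorem says that this is hard to beat, even with many units.

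**Theorem 2 (no advantage over a constant).** For every $\varepsilon>0$ there is $\delta>0$ such that the following holds. Given $m\ge n$ samples with labels in $\{0,1\}$ and integer features in $[-m,m]$, it is NP-hard to distinguish:

- **YES.** Some ReLU with $b=0$ has error at most $m^{\varepsilon}$.
- **NO.** Every sum of at most $m^\delta$ ReLUs has error at least $(1/4-m^{-\delta})m$.

The exponents in $n$, $m$ and $nm$ that follow from Theorem 1 are all optimal unless $\mathrm P=\mathrm{NP}$.

**Theorem 3 (algorithm).** For arbitrary rational data, a deterministic polynomial-time algorithm finds a ReLU with error at most $\min(n+3,\,m+1)\cdot\mathrm{OPT}$.

The reduction has two further consequences. The second concerns the bounded-norm learning model of [MR].

**Corollary 4.** Fix $0<\varepsilon<1/3$.

1. Unless NP has quasi-polynomial-time algorithms, $\mathrm{OPT}$ cannot be approximated in polynomial time within $m/2^{(\log m)^{2/3+\varepsilon}}$, even on Boolean data.
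2. Consider distributions with $\|x\|_2\le1$ and $y\in[0,1]$. Let $\mathrm{opt}$ be the least expected squared loss of a ReLU with $\|w\|_2\le 1$ and $|b|\le1$. Unless $\mathrm{NP}=\mathrm{RP}$, no $\mathrm{poly}(n,1/\eta)$-time learner outputs, with probability $2/3$, a ReLU of any norm with expected loss at most $n^{1-\varepsilon}\,\mathrm{opt}+\eta$.

### 1.3 Method and credit

We turn a Subset Sum instance into a system of linear inequalities with designated variables $u_z$. In the YES case, very few $u_z$ need to be nonzero.

In the NO case, suppose that only a moderate number of the $u_z$ are large. List recovery then leaves only polynomially many candidate partial solutions. Some small prime distinguishes all these candidates and refutes all the complete ones. The system has a block for every small prime, and the block for this prime is infeasible.

The system is much larger than its number of designated variables. Composing it with itself makes that overhead negligible.

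Several ingredients are borrowed. Umans [U] used dispersers to create gaps for minimum-weight problems on general circuits. Marx [M] created gaps by imposing a test for every member of a perfect hash family. Self-composition is a standard amplification device (see [ABSS]), and encoding inequalities as samples follows [MR]. The main new step is Lemma 6, which carries out the list-recovery argument within linear inequalities that tolerate additive error.

## 2. Parameters and list recovery

We reduce from Subset Sum: given nonnegative integers $c_1,\dots,c_N,B$, decide whether $\sum_i a_ic_i=B$ for some $a\in\{0,1\}^N$. By padding with zeros, we assume that $N\ge2$ and that all the integers are below $2^N$.

Let $r\ge2$ be an integer parameter, and let $g$ be the least power of two with $g\ge2N^2r$. In particular $g\ge16$. Put
$$h=g^r,\qquad q=g^{r+1},\qquad F=\mathbb F_q,\qquad \Sigma=F^r,$$
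$$Q=|\Sigma|=g^{r^2+r},\qquad L=h^r=g^{r^2},\qquad K=Nq\le g^{r+2}.$$
Constants in $O(\cdot)$ do not depend on $N$ or $r$.

We use the Parvaresh–Vardy code [PV], in the $\mathbb F_2$-linear form noted by Cheraghchi [C]. Fix an irreducible polynomial $E\in F[Y]$ of degree $N$. In characteristic two, $F$ and $E$ can be constructed deterministically in time $\mathrm{poly}(N,\log q)$ [S]. For $a\in\{0,1\}^N$ and $\alpha\in F$, define
$$f_a=\sum_i a_iY^{i-1},\qquad f_{a,j}=f_a^{h^j}\bmod E,\qquad \Gamma_\alpha(a)=\big(f_{a,0}(\alpha),\dots,f_{a,r-1}(\alpha)\big)\in\Sigma .$$
Since $h$ is a power of two, each $\Gamma_\alpha$ is $\mathbb F_2$-linear.

For $T\subseteq\Sigma$, call $a$ *$T$-heavy* if $\Gamma_\alpha(a)\in T$ for at least $q/(2N)$ values of $\alpha$. The following argument is due to Guruswami, Umans and Vadhan [GUV].

**Lemma 5.** If $|T|<L$, then fewer than $L$ strings are $T$-heavy.

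*Proof.* A polynomial in $r$ variables with degree less than $h$ in each variable has $L>|T|$ coefficients. So some nonzero such polynomial $H$ over $F$ vanishes on $T$.

Let $a$ be $T$-heavy. The univariate polynomial $H(f_{a,0},\dots,f_{a,r-1})$ has degree less than $Nrh$ and at least $q/(2N)\ge Nrh$ roots, so it is zero. Reducing modulo $E$ shows that $f_a$ is a root, in the field $F[Y]/(E)$, of
$$H(X,X^h,\dots,X^{h^{r-1}}).$$
This polynomial in $X$ is nonzero by uniqueness of base-$h$ expansions, and it has degree less than $L$. Distinct strings $a$ give distinct roots. ∎

## 3. A robust system of inequalities

A *simple inequality* has the form
$$\sum_{\xi\in A}\xi\le\sum_{\xi\in A'}\xi,\tag{1}$$
where $A,A'$ are disjoint, possibly empty, sets of real variables. An assignment satisfies (1) *loosely* if the left side exceeds the right side by at most $|A|+1$. A *loose solution* of a system satisfies all its inequalities loosely.

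**Lemma 6.** In time $g^{O(r^2)}$ one can construct a system $G$ of simple inequalities and positive integers $M\le D=g^{O(r^2)}$ as follows. The system has at most $D$ variables and at most $D$ inequalities. Its variables include $v$ and $u_z$ for $z\in\Sigma$.

(a) In the YES case of Subset Sum, there are a set $Z\subseteq\Sigma$ with $|Z|\le K$ and an exact solution with values in $\{0,1,M\}$ such that $v=1$ and $u_z=M\cdot\mathbf 1[z\in Z]$.

(b) In the NO case, every loose solution with $v>4$ has $u_z>4$ for at least $L$ symbols $z$.

### 3.1 Construction

Let $\mathcal P$ consist of the first $2N^3L^2$ odd primes. Its largest element $p_*$ is $g^{O(r^2)}$. Set
$$M=16NL+3p_*^2+2 .$$
For $p\in\mathcal P$, define the *fingerprint*
$$\phi_p(a)=\Big(\sum_i a_i2^{i-1},\ \sum_i a_ic_i\Big)\bmod p\ \in\mathbb Z_p^2 .$$
We apply $\phi_p$ and $\Gamma_\alpha$ to strings shorter than $N$ by padding on the right with zeros. Let $e_t$ be the $t$-th unit vector. Appending a $0$ to a string of length $t-1$ changes neither value. Appending a $1$ adds $\phi_p(e_t)$ and $\Gamma_\alpha(e_t)$, respectively.

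Besides $v$ and the $u_z$, the variables are $s,s_1,\dots,s_M$, together with
$$\mu_t^{p,\alpha}(\kappa,z)\quad(0\le t\le N),\qquad \pi_t^p(\kappa)\quad(1\le t\le N),$$
for $p\in\mathcal P$, $\alpha\in F$, $\kappa=(\kappa_1,\kappa_2)\in\mathbb Z_p^2$ and $z\in\Sigma$. It is essential that $\pi$ does not depend on $\alpha$.

For all these indices and all $1\le t\le N$, impose:

- **(G0)** $v\le s_i$ for each $i$, and $\sum_i s_i\le s$.
- **(G1)** $s\le\mu_0^{p,\alpha}(0,0)$.
- **(G2)** $\mu_{t-1}^{p,\alpha}(\kappa,z)\le\mu_t^{p,\alpha}(\kappa,z)+\mu_t^{p,\alpha}\big(\kappa+\phi_p(e_t),\,z+\Gamma_\alpha(e_t)\big)$.
- **(G3)** $\mu_N^{p,\alpha}(\kappa,z)\le0$ whenever $\kappa_2\not\equiv B\pmod p$.
- **(G4)** $\mu_t^{p,\alpha}(\kappa,z)\le u_z$.
- **(G5)** $\mu_t^{p,\alpha}(\kappa,z)\le\pi_t^p(\kappa)$, $\ 0\le\pi_t^p(\kappa)$, and $\sum_\kappa\pi_t^p(\kappa)\le s$.

Since $p$ is odd, $\phi_p(e_t)\ne0$, so the two variables on the right of (G2) are distinct. All the inequalities are therefore simple. The size and time bounds follow by counting indices.

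### 3.2 Proof of Lemma 6(a)

Let $a$ solve the Subset Sum instance, and let $a_{\le t}$ be its prefix of length $t$. Set $v=s_i=1$ and $s=M$. Give the value $M$ to all variables
$$\mu_t^{p,\alpha}\big(\phi_p(a_{\le t}),\Gamma_\alpha(a_{\le t})\big)\qquad\text{and}\qquad\pi_t^p\big(\phi_p(a_{\le t})\big),$$
and to $u_z$ for $z$ in the set
$$Z=\{\Gamma_\alpha(a_{\le t}):\alpha\in F,\ 1\le t\le N\}.$$
Set all other variables to zero. Then (G0)–(G5) hold, and $|Z|\le Nq=K$. ∎

### 3.3 Proof of Lemma 6(b)

Take a loose solution with $v>4$. Suppose for contradiction that $T=\{z:u_z>4\}$ has fewer than $L$ elements. By (G0), each $s_i>2$, and so
$$s>2M-(M+1)=16NL+3p_*^2+1.\tag{2}$$

*Step 1: a small search tree.* Grow a binary tree of strings, starting with the empty string and its two children. Give a string of length $1\le t<N$ its two children exactly when its zero-padding is $T$-heavy. Let $\mathcal T$ be the set of terminal strings of this tree.

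By Lemma 5 there are at most $1+(N-1)(L-1)$ internal nodes. The number of terminal strings is one more, so $|\mathcal T|\le NL$. Each terminal string either has length $N$ or is not $T$-heavy.

*Step 2: a good prime.* Consider the integers

- $\sum_i a_ic_i-B$, for $a\in\mathcal T$ of length $N$;
- $\sum_i(a_i-a_i')2^{i-1}$, for distinct $a,a'\in\mathcal T$ of equal length.

There are at most $(NL)^2$ of them. All are nonzero, since we are in the NO case. Each has absolute value below $4^N$, and hence fewer than $2N$ prime factors. So some $p\in\mathcal P$ divides none of them. Fix this $p$.

For a string $a$ of length $t$, abbreviate
$$\mu_\alpha(a)=\mu_t^{p,\alpha}\big(\phi_p(a),\Gamma_\alpha(a)\big),$$
and, for $t\geq 1$, put $\tilde\pi(a)=\pi_t^p(\phi_p(a))+2$.

By (G5), every number $\pi_t^p(\kappa)+2$ is positive. Terminal strings of equal length have distinct fingerprints. Hence, for each $1\le t\le N$, (G5) gives
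$$\sum_{a\in\mathcal T,\ |a|=t}\tilde\pi(a)\le\sum_\kappa\big(\pi_t^p(\kappa)+2\big)\le s+3p^2+1.\tag{3}$$

*Step 3: averaging.* Fix $\alpha$. Apply (G1) once, and (G2) at each of the $|\mathcal T|-1$ internal nodes. Each application loses at most $2$, so
$$s\le2|\mathcal T|+\sum_{a\in\mathcal T}\mu_\alpha(a).\tag{4}$$

If $a\in\mathcal T$ has length $N$, then $\mu_\alpha(a)\le2$, by (G3) and the choice of $p$.

If $a\in\mathcal T$ is shorter, it is not $T$-heavy. When $\Gamma_\alpha(a)\notin T$, (G4) gives $\mu_\alpha(a)\le6$. The remaining values of $\alpha$ form a fraction less than $1/(2N)$, and for them (G5) gives $\mu_\alpha(a)\le\tilde\pi(a)$.

In both cases,
$$\mathbb E_\alpha\,\mu_\alpha(a)\le6+\frac{\tilde\pi(a)}{2N}.$$
Average (4) over $\alpha$, and use (3) for each of the $N$ lengths:
$$s\le8NL+\tfrac12\,(s+3p^2+1).$$
Thus $s\le16NL+3p^2+1$, contradicting (2). ∎

### 3.4 Composition

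Consider the complete $\Sigma$-ary tree of depth $r$. Its nodes are the words $\tau\in\Sigma^{\le r}$, and the *height* of $\tau$ is $r-|\tau|$. The number of leaves is
$$W=Q^r=g^{r^3+r^2}.$$

Give each node $\tau$ a variable $v_\tau$. For each internal node, take a copy $G_\tau$ of $G$ in which $v$ is $v_\tau$, each $u_z$ is $v_{\tau z}$, and all other variables are fresh. Let $\mathcal S$ be the union of these systems. It has at most $DW$ variables and at most $DW$ inequalities.

**Lemma 7.**

(a) In the YES case, $\mathcal S$ has an exact solution with integer values in $[0,M^r]$, with $v_\varnothing=1$, and with at most $K^r$ nonzero leaf variables.

(b) In the NO case, every loose solution with $v_\varnothing>4$ has at least $L^r$ leaf variables greater than $4$.

*Proof.* For (a), if all letters of $\tau$ lie in $Z$, use in $G_\tau$ the solution of Lemma 6(a) multiplied by $M^{|\tau|}$. Otherwise use the zero solution. These choices agree on shared variables, and the nonzero leaves are those in $Z^r$. For (b), apply Lemma 6(b) level by level. ∎

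## 4. Proof of Theorem 1

**The data set.** There are five *anchor* coordinates $\star_1,\dots,\star_5$, and two coordinates $\xi^+,\xi^-$ for each variable $\xi$ of $\mathcal S$. We write a Boolean vector as its support. Below, $i$ ranges over $1,\dots,5$.

*Global samples*, each repeated $L^r$ times:
$$(\emptyset,0),\qquad(\{\star_i\},1),\qquad(\{\star_1,\dots,\star_5,v_\varnothing^-\},0).$$

*Samples of a node $\tau$ of height $j\ge1$*, each repeated $L^j$ times:

- $(\{\star_i,\xi^+,\xi^-\},1)$ for each variable $\xi$ of $G_\tau$;
- $(\{\xi^+:\xi\in A\}\cup\{\xi^-:\xi\in A'\},0)$ for each inequality (1) of $G_\tau$.

*Samples of a leaf $\tau$*, each included once:
$$(\{\star_i,v_\tau^-\},1).$$

Each anchor has its own sample and each variable has at least five, so $n\le m$. Since $L\le Q/2$,
$$W\le m\le7L^r+5W+6D\sum_{j=1}^rQ^{r-j}L^j\le18DW .$$
Therefore
$$g^{r^3}\le m\le g^{r^3+O(r^2)},\tag{5}$$
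and the construction takes time $g^{O(r^3)}$.

**YES case.** Take the solution from Lemma 7(a). Set $b=0$, $w(\star_i)=1$ and $w(\xi^\pm)=\pm5\xi$. The ReLU fits every sample exactly, except the samples of leaves with $v_\tau\ne0$, on which it outputs $0$. Its error is at most $5K^r$.

**NO case.** On a finite data set, every halfspace can be written as "predict $1$ if and only if $\langle w,x\rangle>\theta$". We show that it makes at least $L^r$ mistakes. We may assume that it classifies all global samples correctly.

Then $\theta\ge0$, and $w(\star_i)>\theta$ for all $i$. Rescale so that the smallest anchor weight is $1$; by symmetry, say $w(\star_1)=1$. Thus $0\le\theta<1$.

Assign to each variable of $\mathcal S$ the value $\xi:=-w(\xi^-)$. The last global sample gives $5-v_\varnothing\le\theta<1$, so $v_\varnothing>4$. It now suffices to prove the following claim and apply it at the root.

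*Claim.* If $\tau$ has height $j$ and $v_\tau>4$, then there are at least $L^j$ mistakes among the samples of $\tau$ and its descendants.

We use induction on $j$. If $j=0$, the sample $(\{\star_1,v_\tau^-\},1)$ is misclassified, because $1-v_\tau<0\le\theta$.

Let $j\ge1$. If some sample of $\tau$ is misclassified, its $L^j$ copies prove the claim. Otherwise, the samples $(\{\star_1,\xi^+,\xi^-\},1)$ give $w(\xi^+)>\xi-1$ for every variable of $G_\tau$. For each inequality (1) of $G_\tau$, the corresponding sample then gives
$$\sum_{\xi\in A}(\xi-1)-\sum_{\xi\in A'}\xi\ \le\ \sum_{\xi\in A}w(\xi^+)+\sum_{\xi\in A'}w(\xi^-)\ \le\ \theta<1 .$$
So $G_\tau$ is loosely satisfied. By Lemma 6(b), at least $L$ children of $\tau$ have value greater than $4$. Their subtrees are disjoint, and each contributes $L^{j-1}$ mistakes by induction. This proves the claim.

If $\sigma$ is monotone, the rule "$\sigma(\langle w,x\rangle+b)>1/2$" agrees with a halfspace on the data. Each of its mistakes costs at least $1/4$ in squared error. So the error of $\sigma(\langle w,x\rangle+b)$ is at least $L^r/4$.

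**The gap.** By (5),
$$5K^r\le g^{O(r^2)}\le m^{O(1/r)},\qquad \frac{L^r}{4}\ge\frac{m}{g^{O(r^2)}}\ge m^{1-O(1/r)}.\tag{6}$$
Take $r$ to be a sufficiently large constant depending on $\varepsilon$. The reduction then runs in polynomial time, and Theorem 1 follows. ∎

### Proof of Corollary 4

(1) Take $r=\lceil(\log N)^k\rceil$ for a constant $k$. The reduction takes quasi-polynomial time, and $\log m=\Theta((\log N)^{3k+1})$. By (6), the gap is at least $m/2^{O((\log N)^{2k+1})}$. Choose $k$ with $(2k+1)/(3k+1)<2/3+\varepsilon$.

(2) Use the reduction of Theorem 1 with parameter $\varepsilon/3$. The YES weight vector has norm at most $U=5nM^r=\mathrm{poly}(N)$. Replace each sample $(x,y)$ by $(x/n,\ y/(nU))$.

The map $(w,b)\mapsto(w/U,\ b/(nU))$ is a bijection on parameters that multiplies every error by $(nU)^{-2}$. It sends the YES solution into the unit ball.

Run the learner on the uniform distribution over the new samples, with $\eta=1/(m(nU)^2)$, and map its output back. In the YES case, with probability at least $2/3$, the resulting ReLU has error at most
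$$n^{1-\varepsilon}m^{\varepsilon/3}+1<m^{1-\varepsilon/3}$$
for large $N$. In the NO case no such ReLU exists. Since we can compute the error of the output, Subset Sum is in RP. ∎

## 5. Proof of Theorem 2

Let $\beta=L^r/W=g^{-r^2}$. Lemma 7(b) forces a $\beta$ fraction of the leaves to be large. We use an expander to raise this fraction to $1-\beta$.

**The expander.** The number $W$ is a perfect square, since $r^3+r^2$ is even. The explicit Margulis–Gabber–Galil multigraph on $W$ vertices is $8$-regular, and its nontrivial normalized eigenvalues have absolute value at most $5\sqrt2/8$ [HLW, §8].

A suitable power of it has degree $\Delta=g^{O(r^2)}$, and all its nontrivial normalized eigenvalues are below $\beta$ in absolute value. By the expander mixing lemma, any two vertex sets of size at least $\beta W$ are joined by an edge. Identify the vertices with the leaves.

Extend $\mathcal S$ by a variable $o_\rho$ for each leaf $\rho$, with the inequalities
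$$0\le o_\rho,\qquad v_\tau\le o_\rho\quad\text{for each neighbor }\tau\text{ of }\rho .$$
The extended system has $n\le(D+1)W$ variables and $I\le(D+\Delta+1)W$ inequalities. View an assignment as a vector $w\in\mathbb R^n$, and write each inequality as $\langle w,\chi\rangle\le0$ with $\chi\in\{0,\pm1\}^n$.

**The data set.** Put $R=(D+\Delta+1)/\beta$ and $m=I+2RW$. Define $x_\rho$ by $\langle w,x_\rho\rangle=v_\varnothing-2o_\rho$. The samples are:

- $(m\chi,0)$, once for each inequality;
- for each leaf $\rho$, $R$ copies of the pair of samples $(0,0)$ and $(x_\rho,1)$.

There are $m$ samples. We have $n\le m$ and $I\le\beta m$, and (5) again holds.

**YES case.** Take $b=0$ and the solution from Lemma 7(a). Let $o_\rho$ be the largest value of a neighbor of $\rho$. The only samples not fitted exactly are those $(x_\rho,1)$ with $o_\rho\ne0$, and on them the output is $0$. The error is at most
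$$R\Delta K^r=g^{O(r^2)}\le m^{O(1/r)} .$$

**NO case.** Let $f$ be a sum of $k\ge1$ ReLUs. We show that its error is at least $(1/4-4k\beta)m$. We may assume that $16k\beta\le1$ and that the error is at most $m$.

Fix one summand $f_0(x)=[\langle w,x\rangle+b]_+$. All summands are nonnegative, so $f_0(m\chi)\le f(m\chi)\le\sqrt m$. Hence every inequality satisfies
$$\langle w,\chi\rangle\le\eta:=\frac{\sqrt m+[-b]_+}{m}.$$

We claim that $\langle w,x_\rho\rangle\le7\eta$ for all but at most $\beta W$ leaves $\rho$.

- If $v_\varnothing<5\eta$, this holds for every $\rho$, because $o_\rho\ge-\eta$.
- If $v_\varnothing\ge5\eta$, consider the assignment $(5/v_\varnothing)\,w$. It has root value $5$ and violates each inequality by at most $1$. By Lemma 7(b), at least $\beta W$ of its leaf variables exceed $4$. All but at most $\beta W$ leaves $\rho$ have such a neighbor, so their rescaled $o_\rho$ exceeds $3$. For these leaves, $\langle w,x_\rho\rangle<0$.

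For each leaf covered by the claim, since $m\ge7$,
$$\langle w,x_\rho\rangle+b\le b+[-b]_++\frac7{\sqrt m}=f_0(0)+\frac7{\sqrt m}.$$
By (5), $1/\sqrt m\le\beta$. Thus $f_0(x_\rho)\le f_0(0)+7\beta$.

Summing over the $k$ units, all but at most $k\beta W$ leaves satisfy $f(x_\rho)\le f(0)+7k\beta$. Each pair of samples belonging to such a leaf contributes
$$f(0)^2+(1-f(x_\rho))^2\ge\tfrac12(1-7k\beta)^2\ge\tfrac12(1-14k\beta).$$
Since $RW\ge(1-\beta)m/2$, the total error is at least
$$\frac m4(1-\beta)(1-k\beta)(1-14k\beta)\ge\Big(\frac14-4k\beta\Big)m .$$

**Parameters.** Choose a constant $r$ so large that the YES error is at most $m^\varepsilon$ and $m\le g^{2r^3}$. Put $\delta=1/(8r)$. Then $\sqrt\beta\le m^{-2\delta}$ and $4\sqrt\beta\le1$. So $4k\beta\le m^{-\delta}$ whenever $k\le m^\delta$. ∎

## 6. Proof of Theorem 3

Like [DWX], we minimize convex upper bounds indexed by candidate sets of active samples. We choose these sets by applying the local-ratio method [BE] to leverage scores.

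**Convex upper bounds.** Let $P=\{i:y_i>0\}$. Write $z_i=\langle w,x_i\rangle+b$ and $\ell_i=([z_i]_+-y_i)^2$. For $A\subseteq P$, define
$$\Phi_A(w,b)=\sum_{i\notin P}\ell_i+\sum_{i\in A}(z_i-y_i)^2+\sum_{i\in P\setminus A}\big(y_i^2+[z_i-y_i]_+^2\big).$$
The term indexed by $i$ is at least $\ell_i$, so $\Phi_A$ bounds the error from above. For $i\notin P$ we have $\ell_i=([z_i]_++|y_i|)^2$. With auxiliary variables for the positive parts, minimizing $\Phi_A$ is therefore a convex quadratic program with linear constraints. Such programs can be solved exactly in polynomial time [KTK].

**Leverage scores.** Let $a_i=(x_i,1,y_i)$, and let $d\le\min(n+2,m)$ be the rank of $\{a_i:i\in P\}$. For $i\in A$, put
$$\lambda_i(A)=a_i^{\mathsf T}\Big(\sum_{j\in A}a_ja_j^{\mathsf T}\Big)^{\dagger}a_i ,$$
where $\dagger$ denotes the pseudoinverse. These numbers are positive. They are the diagonal entries of an orthogonal projection of rank at most $d$, so their sum is at most $d$. By Cauchy–Schwarz, every vector $u$ satisfies
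$$\langle a_i,u\rangle^2\le\lambda_i(A)\sum_{j\in A}\langle a_j,u\rangle^2.\tag{7}$$

**Algorithm.**

1. Set $A_0=P$, and give each $i\in P$ a budget of $y_i^2$.
2. While $A_k\neq\emptyset$, subtract $t_k\lambda_i(A_k)$ from the budget of each $i\in A_k$, where $t_k$ is the largest value that keeps all budgets nonnegative. Let $A_{k+1}$ be the set of indices whose budget is still positive.
3. Minimize $\Phi_{A_k}$ for every set produced, including the final empty set. Return the resulting ReLU of least error.

There are at most $m$ rounds. Each round applies to the budget vector a rational linear map determined by leverage scores of the input and the choice of an exhausted index. These maps have polynomial bit length, and so does their product. The algorithm thus runs in polynomial time.

**Analysis.** Fix any $(w,b)$, and let $S=\{i\in P:z_i\le0\}$. The error of this ReLU is $E_1+E_2$, where
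$$E_1=\sum_{i\in S}y_i^2,\qquad E_2=\sum_{i\notin S}\ell_i .$$
Let $k$ be the first index with
$$\sum_{i\in S\cap A_k}\lambda_i(A_k)\le\frac d{d+1}.\tag{8}$$
It exists because the last set is empty. Put $A=A_k$.

Each round $j<k$ removes at most $d\,t_j$ from all the budgets together, and at least $d\,t_j/(d+1)$ from the budgets of $S$. The latter initially sum to $E_1$. The indices in $P\setminus A$ have exhausted their budgets, so
$$\sum_{i\in P\setminus A}y_i^2\le(d+1)E_1 .$$

Next apply (7) with $u=(w,b,-1)$. By (8), the indices in $S\cap A$ contribute at most a $d/(d+1)$ fraction of $\sum_{i\in A}(z_i-y_i)^2$. Hence
$$\sum_{i\in A}(z_i-y_i)^2\le(d+1)\sum_{i\in A\setminus S}(z_i-y_i)^2=(d+1)\sum_{i\in A\setminus S}\ell_i .$$

Finally, for $i\in P\setminus A$, the term $[z_i-y_i]_+^2$ is zero if $i\in S$ and is at most $\ell_i$ otherwise.

Adding these bounds gives $\Phi_A(w,b)\le(d+1)(E_1+E_2)$. The returned ReLU therefore has error at most $(d+1)\,\mathrm{OPT}$, and $d+1\le\min(n+3,m+1)$. ∎
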